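\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\bC}{\mathbf C}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\greg}{\operatorname{gen-reg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\graph}{\operatorname{graph}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

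\begin{document}

\title{A short proof of the regularity of stable CMC integral varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the regularity theorem of Bellettini and Wickramasekera for codimension $1$ integral varifolds that are stationary and stable, on their regular parts, for volume-preserving deformations. The minimal case, due to Wickramasekera, is reproved rather than used. The main device is an excess built from the rotation about an axis. It involves no reference cone, and near a union of half-hyperplanes it decays at a rate independent of the angles between them. Hopf's boundary point lemma then replaces both the regularity theory for blow-ups and the higher regularity theory for touching sheets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article gives a short proof of the following result of Bellettini and Wickramasekera \cite{BW}, which is stated precisely as Theorem \ref{main}.

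\medskip
\noindent\emph{Let $V$ be an integral $n$-varifold in an open subset of $\R^{n+1}$ with mean curvature in $L^p_{\rm loc}$, $p>n$. Suppose that $V$ has no classical singularities, that at touching singularities the two pieces coincide only on a null set, and that the regular part of $V$ is stationary and stable for volume-preserving deformations. Then, off a closed set of dimension at most $n-7$, the support of $V$ is locally one smooth disc of constant mean curvature (CMC), or two such discs touching tangentially.}
\medskip

For embedded hypersurfaces whose singular set is known in advance to have locally finite $(n-2)$-dimensional measure, this is the theory of Schoen and Simon \cite{SS}. Bellettini \cite{Bel} found a short proof of their sheeting theorem, and \cite{MX,WZ} treat immersions under similar size assumptions. Removing the size assumption for minimal hypersurfaces is the subject of Wickramasekera's long paper \cite{Wic}. The proof in \cite{BW} adapts that paper, refers to it for many details, and adds a higher regularity argument. To our knowledge, later work without a size assumption, such as \cite{BW2,MW}, follows the same route. We use no result of \cite{SS}, \cite{Wic} or \cite{BW}. The classical results that we do use are listed in Section \ref{quoted}.

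\subsection{Where the proof is shortened}
\emph{Near a union of half-hyperplanes}, \cite{Wic} and \cite{BW} measure the distance to a reference cone. The half-hyperplanes may cluster at several scales. This leads to one blow-up argument for a fixed cone and another for nearly flat cones, the second with an inner induction on the number of half-hyperplanes and with decay at one of $2q-3$ scales. We fix only the axis and measure the tangential part of the rotation field about it. One decay lemma at one scale then covers all cases (Lemma \ref{decay}). The estimate behind it comes from a single test vector field, with no decomposition of a neighbourhood of the axis.

\emph{Near a hyperplane}, we develop no regularity theory for blow-ups. If the sheets of a blow-up do not coincide, we magnify at one point where a ball touches their coincidence set. There Hopf's lemma produces a union of half-hyperplanes, which Lemma \ref{decay} and the absence of classical singularities exclude.

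\emph{For touching sheets}, Hopf's lemma shows that the separation $w$ satisfies $|Dw|^2\le Cw$. A cutoff then removes the coincidence set. Neither an improved H\"older exponent nor a $W^{2,2}$ estimate is needed.

\subsection{Ideas taken from earlier work}
The induction on density, the two main steps, and the horizontal variation in Step 3 of Lemma \ref{onesheet} come from \cite{Wic}. The localization of stability and the exclusion of triple touching follow \cite{BW}. The tilt inequality and the slicing argument are from \cite{SS}, and the iteration in Section \ref{small} is that of \cite{Bel}. The use of monotonicity at points of high density goes back to Hardt and Simon \cite{HS}. The plan of Section \ref{books}, including the reflection argument, is Simon's \cite{Sim93}, and our field $G\xi$ is a modification of his. Quadratic growth away from a contact set is familiar from the obstacle problem \cite{Caf}.

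\section{Main theorems}

\subsection{Definitions and statements}
Let $n\ge2$ and let $V$ be an integral $n$-varifold in an open set $U\subset\R^{n+1}$. We write $\spt V$ for its support, $\Theta$ for its density, $\nu$ for its unit normal (defined up to sign) and $\nabla$ for the tangential gradient. Unless otherwise indicated, integrals are with respect to $\|V\|$. Let $P=\{x_{n+1}=0\}$, let $\pi(x)=x'$ be the projection onto $P$, and let $B^n_s$ denote discs in $P$. Put $\M u=\dv\big(Du/\sqrt{1+|Du|^2}\big)$.

A point $X\in\spt V$ belongs to $\reg V$ (respectively $\reg_1V$) if $\spt V$ is a smooth (respectively $C^1$) embedded hypersurface near $X$, and $\sing V=\spt V\setminus\reg V$. It is a \emph{classical singularity} if near $X$ the support is the union of three or more embedded $C^{1,\alpha}$ hypersurfaces-with-boundary which meet pairwise only along a common boundary through $X$, at least one pair transversely. It is a \emph{touching singularity}, $X\in\sing_TV$, if it is neither classical nor in $\reg_1V$, and near $X$ the support is the union of two embedded $C^{1,\alpha}$ hypersurfaces. The set $\greg V$ consists of $\reg V$ and the touching singularities at which both hypersurfaces are smooth. Put $\Sigma(V)=\spt V\setminus\greg V$. The hypotheses of \cite{BW} are the following.

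\begin{itemize}
\item[(I)] The first variation of $V$ is given by a mean curvature $H\in L^p_{\rm loc}(\|V\|)$ with $p>n$. (We may assume $p<\infty$.)
\item[(II)] $V$ has no classical singularities.
\item[(III)] Each $X\in\sing_TV$ has a neighbourhood in which $\{\Theta=\Theta(X)\}$ is $\Hh^n$-null.
\item[(IV)] In any open set where $\spt V$ is an orientable embedded $C^1$ hypersurface, $V$ is stationary for volume-preserving deformations with respect to some orientation.
\item[(V)] For all $\phi\in C_c^\infty(U\setminus\Sigma(V))$ with $\int_{\greg V}\phi\,d\Hh^n=0$,
\begin{equation}\label{stab}
\int_{\greg V}|A|^2\phi^2\,d\Hh^n\le\int_{\greg V}|\nabla\phi|^2\,d\Hh^n .
\end{equation}
\end{itemize}
Here $A$ is the second fundamental form. By \cite{BdC}, (V) is equivalent to stability under volume-preserving variations whose normal speed is an ambient function.

\begin{thm}[regularity]\label{main}
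Suppose that $V$ satisfies {\rm(I)--(V)}. Then $\sing_TV\subset\greg V$, the set $\sing_TV$ is locally contained in a smooth $(n-1)$-dimensional submanifold, and $\greg V$ is a smooth CMC immersion. The set $\Sigma(V)=\sing V\setminus\sing_TV$ is relatively closed. It is empty if $n\le6$, discrete if $n=7$, and of Hausdorff dimension at most $n-7$ if $n\ge8$.
\end{thm}

Compactness follows as a by-product. We call $V$ \emph{strongly stable} in an open set $O$ if \eqref{stab} holds for all $\phi\in C_c^\infty(O\setminus\Sigma(V))$.

\begin{thm}[compactness]\label{compact}
Let $V_j$ satisfy {\rm(I)--(V)} in $U$, with locally bounded masses and with mean curvatures of modulus $h_j\to h$. Then a subsequence converges to an integral varifold $V$ which satisfies {\rm(I)--(IV)} and the conclusions of Theorem \ref{main}, and is strongly stable near every point. If $h>0$, then $V$ also satisfies {\rm(V)}.
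\end{thm}

Remark \ref{example} explains the restriction in the last sentence.

\subsection{First consequences of the hypotheses}
On a connected smooth piece of $\spt V$ the multiplicity is constant. Indeed it is integer valued, and tangential variations show that it lies in $W^{1,1}_{\rm loc}$. We use (IV) only through the following consequence.
\begin{itemize}
\item[(IV$'$)] There is $h\ge0$ such that, wherever $V$ is a constant multiple of a $C^1$ hypersurface, this hypersurface is smooth with mean curvature of modulus $h$.
\end{itemize}
To see this, note that a small graphical piece solves $\M u={\rm const}$ weakly, and so is smooth. Applying (IV) to two pieces at once shows that the constants have equal modulus.

\begin{df}
$V$ is \emph{sheeted} over a connected open subset $\Omega$ of a hyperplane if the following hold in the part of the cylinder over $\Omega$ under consideration.
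\begin{itemize}
\item[(a)] $\spt V$ is contained in $\greg V$, and is the union of the graphs of distinct smooth functions $\tilde u_1\le\dots\le\tilde u_l$, the \emph{smooth sheets}. Each solves $\M\tilde u=h$ or $\M\tilde u=-h$.
\item[(b)] $V=\sum_{j=1}^q|\graph u_j|$, where the \emph{sheets} $u_1\le\dots\le u_q$ are in $C^{1,1}_{\rm loc}$. Off a closed null set, each $u_j$ locally agrees with a smooth sheet.
\end{itemize}
\end{df}

Because the functions are ordered, this property is local in $\Omega$. Bounds on the first and second derivatives of the smooth sheets pass to the sheets.

\begin{lem}\label{local}
Assume {\rm(I), (II), (IV$'$)}. Near any $X\in\greg V$, $V$ is sheeted over its tangent plane with $l\le2$. If $l=2$, then $\M\tilde u_2=-\M\tilde u_1=h>0$, and $\{\tilde u_1=\tilde u_2\}$ lies in a smooth hypersurface of the plane.
\end{lem}

\begin{proof}
Let $X=0\in\sing_TV$, with smooth graphs $\tilde u_1,\tilde u_2$, and put $w=\tilde u_2-\tilde u_1$. By (II), $Dw=0$ on $\{w=0\}$. Regular points are dense in each graph, so $\M\tilde u_i$ is a constant $\pm h$. Label the graphs so that $\M\tilde u_2\ge\M\tilde u_1$. Then $w$ is a subsolution of a linear elliptic equation. If $w<0$ somewhere, Hopf's lemma in a ball in $\{w<0\}$ touching $\{w=0\}$ gives a contradiction. So $w\ge0$, and the strong maximum principle gives $\M\tilde u_2>\M\tilde u_1$. Thus $\Delta w(0)=2h>0$, and $\{w=0\}$ lies in the smooth hypersurface $Y=\{D_ew=0\}$ for some direction $e$.

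The multiplicity of each graph is constant on each side of $Y$. The two multiplicities have the same sum on both sides, since the tangent cone at $0$ is stationary. If they jump across $Y$, then $w$ and $Dw$ vanish on all of $Y$. In either case the ordered sheets are $C^{1,1}$.
\end{proof}

\begin{lem}\label{strong}
Assume {\rm(I), (II), (IV$'$)}.
\begin{itemize}
\item[(a)] If {\rm(V)} holds, then $V$ is strongly stable in at least one of any two disjoint open sets, and in a neighbourhood of every point.
\item[(b)] If $V$ is strongly stable in $O$, then \eqref{stab} holds for every compactly supported function on the set $O\cap\greg V$ that is Lipschitz on each smooth sheet.
\end{itemize}
\end{lem}

\begin{proof}
(a) If two disjointly supported functions violate \eqref{stab}, so does a combination of them with mean zero. Hence either some ball about $x$ is strongly stable, or $U\setminus\{x\}$ is. In the second case a logarithmic cutoff removes $x$, because $n\ge2$ and $\|V\|(B_s(x))\le Cs^n$.

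(b) By a partition of unity we may work near a touching point. There the function is a pair $\phi_1,\phi_2$ whose difference $d$ vanishes on $\{w=0\}$. Replace $d$ by $\operatorname{sign}(d)(|d|-\eps)_+$ and mollify. The resulting pairs agree near $\{w=0\}$, so they are restrictions of smooth ambient functions. They converge to $(\phi_1,\phi_2)$ in $W^{1,2}$.
\end{proof}

Let $\cS(U)$ be the class of varifolds that satisfy (I), (II), (III), (IV$'$) and are strongly stable in $U$. It is preserved by restrictions, rigid motions and dilations. By Lemma \ref{strong} it suffices to prove Theorem \ref{main} in this class. Put
\[
\eta(z,s)=s^{1-n/p}\|H\|_{L^p(B_s(z))}+sh .
\]
This is scale invariant, and $\eta(z,\sigma s)\le\sigma^{1-n/p}\eta(z,s)$ for $\sigma\le1$. A sequence in $\cS(U)$ is \emph{admissible} if its masses are locally bounded and $\eta\to0$ on every ball $B\Subset U$. We write $V_s$ for the image of $V$ under $x\mapsto x/s$ when $s$ is a scale.

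\subsection{Results used without proof}\label{quoted}
Besides linear elliptic theory \cite{GT}, we use the following. Constants depend on $n$, $p$ and a bound for the mass ratios, and we assume $\eta\le1$.

\step{Allard's theory} \cite{All,Sim83}. An admissible sequence subconverges to a stationary integral varifold. The supports converge locally in the Hausdorff sense, and density is upper semicontinuous along the sequence. If the limit is a hyperplane of multiplicity one, the varifolds are eventually $C^{1,\alpha}$ graphs of multiplicity one. The $C^1$ regular points are dense in the support.

\step{Monotonicity} \cite[\S\S17--18]{Sim83}. We have
\[
s^{-n}\|V\|(B_s(z))=|B_1^n|\,\Theta(z)+\int_{B_s(z)}\frac{((x-z)\cdot\nu)^2}{|x-z|^{n+2}}+O(\eta(z,s)).
\]
Write $I(z)$ for this integral when $s=1$. Fix a smooth, radially nonincreasing $\psi\ge0$ with $\psi=1$ on $B_1$ and support in $B_2$. Integration in $s$ gives
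\begin{equation}\label{mono}
\int\psi(x-z)\ge\Theta(z)\int_{\R^n}\psi\,dx'+I(z)-C\eta(z,2).
\end{equation}
If $f$ is affine, $|Df|=1$ and $|f|\le4s$ on $\spt V\cap B_{2s}(z)$, the mean value and Caccioppoli inequalities give
\begin{equation}\label{height}
\sup_{\spt V\cap B_s(z)}f^2+s^{2-n}\int_{B_s(z)}|\nabla f|^2\le Cs^{-n}\int_{B_{2s}(z)}f^2+Cs^2\eta(z,2s).
\end{equation}

\step{Almgren's Lipschitz approximation} \cite[Corollary 3.11]{Alm} (see also \cite[5.4]{Bra}). We need only this part. Let an integral varifold in $B_{10}$ be close enough to $q|P|$, both as a varifold and in height, and let $\|H\|_{L^p}$ be small enough. Then there is $Z\subset B_4^n$ such that the multiplicities above almost every point of $B^n_4\setminus Z$ add up to $q$, and
\begin{equation}\label{alm}
\|V\|(\pi^{-1}Z)\le C\int_{B_6}|\nu'|^2+C\|H\|_{L^p}^2,\qquad\text{where }\nu'=\pi(\nu).
\end{equation}

\step{The Michael--Simon inequality} \cite{MS}. On an immersed hypersurface, every compactly supported Lipschitz $\phi\ge0$ satisfies $\|\phi\|_{L^{n/(n-1)}}\le C\int(|\nabla\phi|+|H|\phi)\,d\Hh^n$.

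\step{Stratification} \cite{Whi}. Under (I), the points at which no tangent cone is invariant along a $(d+1)$-dimensional subspace form a set of dimension at most $d$.

\step{Simons' theorem} \cite{Sis}. A stable minimal hypercone of dimension between $2$ and $6$, smoothly embedded away from its vertex, is a hyperplane.

\section{Main steps of the proof: Sheeting and Minimum Distance Theorems}

A \emph{book} is a stationary varifold $\sum_{j=1}^m|L+\R_+\omega_j|$. Here the \emph{axis} $L$ is an $(n-1)$-dimensional subspace, and the $\omega_j\in L^\perp$ are unit vectors, not necessarily distinct, with $\sum\omega_j=0$. Its density at the origin is $m/2$. If a book is not planar, then it has at least three distinct pages, and each has multiplicity less than $m/2$.

\begin{thm}[Sheeting Theorem]\label{sheeting}
Let an admissible sequence $V_k$ in $U$ converge to $q|P|$. Then over each disc compactly contained in $P\cap U$, $V_k$ is sheeted for large $k$, and its $q$ sheets tend to $0$ in $C^{1,1}$.
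\end{thm}

\begin{thm}[Minimum Distance Theorem]\label{mindist}
No admissible sequence converges, in a ball about the origin, to a non-planar book.
\end{thm}

Theorem \ref{sheeting} for $q=1$ follows from Allard's theorem and (IV$'$). We fix $\Theta_0=m/2$ with $m\ge3$ and make the following assumptions.

\smallskip
\noindent{\sc induction hypotheses:} Theorem \ref{sheeting} holds for $q<\Theta_0$, and Theorem \ref{mindist} holds for books of density less than $\Theta_0$.
\smallskip

We then prove Theorem \ref{mindist} for density $\Theta_0$ (Section \ref{mdproof}), and afterwards Theorem \ref{sheeting} for $q=\Theta_0$ if this is an integer (Section \ref{shproof}). The next proposition, proved in Section \ref{small}, is independent of the induction.

\begin{prop}\label{SS}
Theorem \ref{sheeting} holds for every $q$ if $\Hh^{n-2}(\Sigma(V_k))=0$ for all $k$.
\end{prop}

\begin{rem}\label{diag}
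Suppose that $V_k\in\cS(U)$ converge to $V_\infty$, with $\eta$ locally bounded, and that $\Theta(V_\infty,x)<\Theta_0$. A tangent cone of $V_\infty$ at $x$ is the limit of an admissible sequence of rescalings of the $V_k$, and at each stage $k$ may be chosen from any infinite set. So no such cone is a non-planar book. If one is planar, then all $V_k$ with $k$ large are sheeted in a fixed neighbourhood of $x$, and their smooth sheets subconverge smoothly.
\end{rem}

\begin{prop}\label{reduction}
Under the induction hypotheses, if $V\in\cS(U)$, then $\Sigma(V)\cap\{\Theta<\Theta_0\}$ is empty for $n\le6$, discrete for $n=7$, and of dimension at most $n-7$ for $n\ge8$.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the set of cones of density less than $\Theta_0$ that are limits of admissible sequences in $B_1$. It contains the tangent cones of its members. By Remark \ref{diag} and the strong maximum principle, $\bC\in\mathcal C$ is regular wherever it has a planar tangent cone. Along a connected compact part of $\reg\bC$ the approximating varifolds have a constant number of smooth sheets. So \eqref{stab} passes to each component of $\reg\bC$.

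Choose a non-planar $\bC\in\mathcal C$, if there is one, whose subspace of translation invariance has maximal dimension $d$. Then $\bC$ is regular off this subspace. It is not a book, so $d\le n-2$, and Simons' theorem gives $d\le n-7$. Points of $\Sigma(V)\cap\{\Theta<\Theta_0\}$ have no planar tangent cones, so stratification gives the claim for $n\ne7$.

Let $n=7$, and suppose that distinct points $x_i\in\Sigma(V)$ tend to $x$ with $\Theta(x)<\Theta_0$. Blowing up at the scales $|x_i-x|$ gives a cone that is regular off its vertex. This contradicts Remark \ref{diag} at a limit point of $(x_i-x)/|x_i-x|$.
\end{proof}

From now on let $S=S(V)=\{\Theta\ge\Theta_0\}$, a relatively closed set. Propositions \ref{SS} and \ref{reduction} together give:
\begin{equation}\label{offS}
\text{\emph{the conclusion of Theorem \ref{sheeting} holds, for every $q$, in regions disjoint from $S(V_k)$.}}
\end{equation}

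\begin{proof}[Proof of Theorem \ref{main}, once the induction is complete]
Proposition \ref{reduction} now holds for every $\Theta_0$, and density is locally bounded. This gives the size of $\Sigma(V)$. A touching singularity has a planar tangent cone, so it lies in $\greg V$ by Theorem \ref{sheeting}. The remaining assertions are in Lemma \ref{local}.
\end{proof}

\section{Sheeting when the singular set is small}\label{small}

We prove Proposition \ref{SS}. By scaling and covering we may take $U=B_2$ and work over $B_1^n$. In this section integrals are over the immersed hypersurface $M=\greg V$, with respect to $\Hh^n$.

\step{Step 1: the tilt inequality.} For a unit vector $e$ put $f=\nu\cdot e$ and $g=\sqrt{1-f^2}$. Let $\kappa$ be the principal curvature of largest modulus. Then $|\nabla f|\le|\kappa|g$, and so $|\nabla g|\le|A|$. The Cauchy--Schwarz inequality for the other principal curvatures gives $|A|^2-\kappa^2\ge|A|^2/(2n)-h^2$. Since $\Delta f=-|A|^2f$, on $\{g>0\}$ we have
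\[
g\Delta g+|A|^2g^2=|A|^2-|\nabla f|^2/g^2\ge|A|^2/(2n)-h^2 .
\]
By Lemma \ref{strong}(b) we may use $(g-t)_+\phi$ in \eqref{stab}. Integration by parts gives
\[
\int(g-t)_+\phi^2\big(\Delta g+|A|^2(g-t)\big)\le\int(g-t)_+^2|\nabla\phi|^2 .
\]
Hence, for $0<t\le1/(4n)$,
\begin{equation}\label{tilt}
\int_{\{g>t\}}\Big(1-\frac tg\Big)|A|^2\phi^2\le4n\int_{\{g>t\}}\big(g^2|\nabla\phi|^2+h^2\phi^2\big).
\end{equation}
Letting $t\to0$, and using $A=0$ almost everywhere on $\{g=0\}$, we get
\begin{equation}\label{schoen}
\int|A|^2\phi^2\le4n\int\big(g^2|\nabla\phi|^2+h^2\phi^2\big).
\end{equation}
Since $\Hh^{n-2}(\Sigma(V))=0$ and mass ratios are bounded, there are cutoffs that vanish near $\Sigma(V)$, tend to $1$ elsewhere, and have Dirichlet integrals tending to $0$. So these inequalities, and the Michael--Simon inequality, hold for bounded test functions whose support meets $\Sigma(V)$.

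\step{Step 2: a pointwise bound.} Take $e=e_{n+1}$ and $0<\delta\le1/(4n)$. Put
\[
t_i=\delta(1-2^{-i-1}),\quad t_i'=\tfrac12(t_i+t_{i+1}),\quad\rho_i=\tfrac32+2^{-i-2},\quad a_i=\Hh^n(M\cap B_{\rho_i}\cap\{g>t_i\}).
\]
Let $\phi_i$ be a standard cutoff between $B_{\rho_{i+1}}$ and $B_{\rho_i}$. Apply the Michael--Simon inequality to $\phi_i\min\{1,(g-t_i')_+/(t_{i+1}-t_i')\}$. Then use the Cauchy--Schwarz inequality and \eqref{tilt} with $t=t_i$. With $C=C(n,\delta)$ this gives
\[
a_{i+1}^{(n-1)/n}\le C^{i+1}\Big(a_i+\int_{\{g>t_i'\}}\phi_i|A|\Big)\le C^{i+1}a_i .
\]
So $a_i\to0$ if $a_0$ is small, which holds for large $k$ by varifold convergence. Thus $g\le\delta$ on $M\cap B_{3/2}$.

\step{Step 3: the sheets.} The set $B^n_{5/4}\setminus\pi(\Sigma(V))$ is open and connected, and $V$ is sheeted over it by Lemma \ref{local} and Step 2. Since $\Hh^{n-1}(\pi(\Sigma(V)))=0$, the smooth sheets extend to Lipschitz weak solutions on $B^n_{5/4}$, which are therefore smooth. Their graphs exhaust the support because regular points are dense. If $\tilde u_i\le\tilde u_j$ are distinct and touch, the strong maximum principle gives $\M\tilde u_i<\M\tilde u_j$. So at most two pass through any point, and every point lies in $\greg V$. Lemma \ref{local} now shows that $V$ is sheeted over $B^n_{5/4}$. There are $q$ sheets by convergence of mass, and elliptic estimates give their convergence to $0$. \qed

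\section{Decay near books}\label{books}

Fix an axis $L$. Write $x=(y,\xi)\in L\times L^\perp$, $\xi=re^{i\varphi}$ and $\nu=(\nu_y,\nu_\xi)$. Let $J$ be the rotation of $L^\perp$ by a right angle. The squared length of the tangential part of the rotation field $J\xi$ is
\[
e_L=(\xi\cdot\nu)^2+r^2|\nu_y|^2 .
\]
For $V\in\cS(B_{10})$ define the \emph{excess} by
\[
E(V,L)^2=\int_{B_{10}}e_L+\eta(0,10).
\]
Let $\cN(V,L)$ be the essential range of $\pm\nu$ on $\{|y|<1,\ 1<r<2\}$. Define the \emph{opening} $\theta(V,L)$ as the maximum of $|a\wedge b|$ over $a,b\in\cN(V,L)$.

A stationary integral varifold with $e_L=0$ almost everywhere has $x\cdot\nu=0$ and $\nu_y=0$. It is therefore a cone invariant along $L$, that is, a book.

\subsection{A priori estimates}

\begin{lem}\label{apriori}
There is $\tau_0=\tau_0(n,p,m)\in(0,1/8)$ with the following property. Let an admissible sequence $V_k$ in $B_{10}$ converge to a book, possibly planar, with axis $L$ and density $\Theta_0$. Suppose that
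\[
S(V_k)\subset\{r<\tau_0\},\qquad E(V_k,L)\le\lambda_k,\qquad0<\lambda_k=o(\theta(V_k,L)).
\]
Then $S(V_k)\cap B_4$ converges to $L\cap B_4$ in the Hausdorff sense, and the estimates \eqref{sheets}--\eqref{key} below hold for large $k$.
\end{lem}

\begin{proof}
We drop the index $k$. The symbol $o(1)$ refers to $k\to\infty$ with all other parameters fixed. Constants do not depend on the sequence.

\step{Step 1: the sheets.} By \eqref{offS}, on compact subsets of $B_{10}\cap\{r>\tau_0\}$ the varifold consists of $m$ sheets. We write them as graphs $\varphi=\varphi_j(y,r)$. On such a graph, with $W=(1+r^2|D\varphi|^2)^{1/2}$, the area element is $W\,dy\,dr$, and
\[
\nu=\frac{e_\varphi-rD\varphi}{W},\qquad e_L=\frac{r^4|D\varphi|^2}{W^2},\qquad\dv\frac{r^2D\varphi}{W}=\pm hr .
\]
Since $h\le\lambda^2$, the Poincar\'e inequality and Schauder estimates on the smooth sheets give
\begin{equation}\label{sheets}
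|\varphi_j-\varphi_j(0,1)|+|D\varphi_j|+|D^2\varphi_j|\le C\lambda .
\end{equation}
Here $C$ depends on the compact set. Let $\omega_j=e^{i\varphi_j(0,1)}$ and $\bn_j=J\omega_j$. Then $\nu=\bn_j+O(\lambda)$ on sheet $j$, so $\max|\bn_i\wedge\bn_j|=\theta+O(\lambda)$. The quadratic form
\[
Q(a)=\sum_j(a\cdot\bn_j)^2\qquad(a\in L^\perp)
\]
has trace $m$ and determinant $\sum_{i<j}|\bn_i\wedge\bn_j|^2$. Hence $Q(a)\ge c\theta^2|a|^2$, and $\lambda^2=o(Q(a))$ uniformly for unit vectors $a$.

\step{Step 2: the tilt near the axis.} For a unit vector $a\in L^\perp$ put $f=Ja\cdot\xi$, so that $|\nabla f|^2=(a\cdot\nu)^2+|\nu_y|^2$. Let $\zeta=\zeta_0(y)\chi(r)$, where $\zeta_0$ is a fixed cutoff, $\chi=1$ for $r\le\tau$, $\chi=0$ for $r\ge2\tau$, and $|\chi'|\le2/\tau$. Suppose that \eqref{sheets} holds on $\spt\zeta_0\cap\{\tau\le r\le2\tau\}$. Testing the first variation with $\zeta^2fJa$ gives
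\[
\int\zeta^2|\nabla f|^2=\int\chi^2f\,(Ja\cdot\nu)\,\nu_y\cdot D\zeta_0^2-\int\zeta_0^2f\,\nabla f\cdot D\chi^2+O(\lambda^2).
\]
We have $f\,(Ja\cdot\nu)=\xi\cdot\nu-(a\cdot\xi)(a\cdot\nu)$, so the first integrand on the right is at most $C\zeta|\nabla f|\,e_L^{1/2}$. The second is supported on a set of measure at most $C\tau$, on which $|f|/r+|\nabla f|\le CQ(a)^{1/2}$ by \eqref{sheets}. Therefore
\begin{equation}\label{neartilt}
\int\zeta^2\big((a\cdot\nu)^2+|\nu_y|^2\big)\le(C\tau+o(1))\,Q(a).
\end{equation}
Taking $\tau=1$, and using \eqref{sheets} for $r\ge1$, we obtain
\begin{equation}\label{alltilt}
\int_{\{|y|<6,\,r<4\}}\big((a\cdot\nu)^2+|\nu_y|^2\big)\le CQ(a).
\end{equation}

\step{Step 3: monotonicity at points of $S$.} We claim that for $z=(z_y,z_\xi)\in S\cap B_4$, with $C$ independent of $\tau_0$,
\begin{equation}\label{prekey}
I(z)+\int_{B_1(z)}|\nu_y|^2\le C\big(\lambda^2+Q(z_\xi)\big).
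\end{equation}
For this step use coordinates centred at $z$, and regard $\psi$ as a function of $(y,r)$. Fix $b\in C_c^\infty((2,3))$ with $b\ge0$ and integral $1$. Put
\[
\Psi(y)=\int_0^\infty\psi(y,t)\,dt,\qquad G(y,r)=\frac1r\int_0^r\big(\psi(y,t)-b(t)\Psi(y)\big)\,dt .
\]
As a function of $x$, $G$ is smooth, nonnegative and compactly supported. Hence $|DG|^2\le CG$. Also $G=1$ on $B_1$, and $G_r/r$ is bounded. Since $\dv_V\xi=1+|\nu_y|^2$,
\[
\dv_V(G\xi)=\psi-b\Psi+G|\nu_y|^2-\frac{G_r}{r}(\xi\cdot\nu)^2-(\xi\cdot\nu)\,\nu_y\cdot D_yG .
\]
It follows that
\[
\int\psi+\frac12\int G|\nu_y|^2\le\int b\Psi+C\int_{\spt G}(\xi\cdot\nu)^2+C\lambda^2 .
\]
The support of $b\Psi$ lies in the region covered by the sheets. There the map $x\mapsto(y,r)$ is $m$-to-one on $V$, counting multiplicity. Its Jacobian is $|\nu\cdot e_\varphi|\ge1-|\nu_y|^2-(\xi\cdot\nu)^2/r^2$. By the area formula,
\[
\int b\Psi\le\Theta_0\int_{\R^n}\psi\,dx'+C\int_{\spt b\Psi}\big(|\nu_y|^2+(\xi\cdot\nu)^2\big).
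\]
In the original coordinates, both error integrands are at most $C(e_L+(z_\xi\cdot\nu)^2)$. Now \eqref{mono} and \eqref{alltilt} give \eqref{prekey}.

\step{Step 4: $S$ is close to the axis.} We use the identity
\begin{equation}\label{split}
(x-z)\cdot\nu=\xi\cdot\nu+(y-z_y)\cdot\nu_y-z_\xi\cdot\nu .
\end{equation}
Let $\tau=8\tau_0$. Each sheet has area at least $c\tau^n$ in $B_\tau(z)\cap\{r>\tau/2\}$. Integrating $(z_\xi\cdot\nu)^2$ over this set, and using \eqref{sheets} and \eqref{prekey}, gives
\[
c\tau^nQ(z_\xi)\le C_\tau\lambda^2+C\tau^{n+2}I(z)\le C_\tau\lambda^2+C\tau^{n+2}Q(z_\xi).
\]
We fix $\tau_0$ so small that the last term is absorbed. Then for all $z\in S\cap B_4$,
\begin{equation}\label{key}
Q(z_\xi)+I(z)+\int_{B_1(z)}|\nu_y|^2\le C\lambda^2 .
\end{equation}
In particular $|z_\xi|\le C\lambda/\theta\to0$. So \eqref{sheets} extends to compact subsets of $B_4\setminus L$, and \eqref{neartilt} holds for every $\tau\in(0,1)$ when $\spt\zeta_0\subset\{|y|<3\}$.

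\step{Step 5: $S$ has no gaps.} Suppose that, along a subsequence, $S$ misses a ball $B_{2\delta}(y_0)\subset B_4$ with $y_0\in L$. By Proposition \ref{reduction}, $\Sigma(V)$ is $\Hh^{n-2}$-null in this ball, so \eqref{schoen} applies with $e=\bn_1$. For this choice $g^2=(\omega_1\cdot\nu)^2+|\nu_y|^2$, and $Q(\omega_1)\le C\theta^2$. By \eqref{alltilt}, $\int_{B_\delta(y_0)}|A|^2\,d\Hh^n\le C_\delta\theta^2$. The tube $\{|y-y_0|<\delta/2,\ r\le\tau\}$ has mass at most $C\tau$, so the integral of $|A|$ over it is at most $C_\delta\tau^{1/2}\theta$.

By Sard's theorem and the coarea formula there is $y$ with the following properties. The disc $\{y\}\times\{r\le\tau\}$ misses $\Sigma(V)$. It meets $\greg V$ in a compact immersed curve with boundary on $\{r=\tau\}$. Along this curve $\int|A|\,d\Hh^1\le C_\delta\tau^{1/2}\theta$.

Choose $i,j$ with $|\bn_i\wedge\bn_j|\ge\theta/2$. Along the arc that enters the disc on sheet $i$, the normal stays within $(C_\delta\tau^{1/2}+o(1))\theta$ of $\bn_i$. So this arc crosses the disc, staying within $(C_\delta\tau^{1/2}+o(1))\theta\tau$ of the diameter in the direction $\omega_i$. The same holds for $j$. For small $\tau$ the endpoints of the two arcs interlace on the circle, so the arcs meet. At a common point their normals are not parallel. This is impossible in $\greg V$.
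\end{proof}

\subsection{The decay lemma}
Let $V\in\cS(B_{10})$ and $\lambda>0$. We say that $(V,L,\lambda)$ is \emph{$\eps$-open} if
\begin{itemize}
\item[(i)] $0\in S$, and $\|V\|(B_s)\le(\Theta_0+\frac14)|B^n_s|$ for all $s\le10$;
\item[(ii)] $S\subset\{r<\tau_0\}$;
\item[(iii)] $E(V,L)\le\lambda\le\eps\,\theta(V,L)$.
\end{itemize}
A sequence of $\eps_k$-open triples with $\eps_k\to0$ subconverges, after rotations, to a book. By (i) the density of this book is $\Theta_0$, so Lemma \ref{apriori} applies.

\begin{lem}\label{decay}
There are $\eps_0$, $\sigma\in(0,1/10)$ and $C_1$, depending only on $n,p,m$, such that the following holds. If $(V,L,\lambda)$ is $\eps_0$-open, then there is an axis $L'$ such that $(V_\sigma,L')$ satisfies {\rm(i)} and {\rm(ii)}, and
\[
E(V_\sigma,L')\le\frac\lambda4,\qquad\dist(L',L)\le\frac{C_1\lambda}{\theta(V,L)},\qquad\dist_{\Hh}\big(\cN(V_\sigma,L'),\cN(V,L)\big)\le C_1\lambda .
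\]
\end{lem}

\begin{proof}
It suffices to prove the conclusion along a subsequence of any sequence of $\eps_k$-open triples with $\eps_k\to0$. We keep the notation of Lemma \ref{apriori}. Put $\vartheta^2=\max_{Q(a)=1}(a\cdot\nu)^2$. By \eqref{neartilt} for a $Q$-orthonormal basis, and by \eqref{key} at points of $S$ along the axis, for small $\tau$ we have
\begin{equation}\label{tube}
\int_{\{|y|<2,\,r<\tau\}}\vartheta^2\le C\tau+o(1),\qquad\int_{\{|y|<2,\,r<\tau\}}|\nu_y|^2\le C\lambda^2 .
\end{equation}

\step{Step 1: the blow-up.} By \eqref{sheets}, the functions $r(\varphi_j-\varphi_j(0,1))/\lambda$ subconverge in $C^1_{\rm loc}$ on the half-ball $\{X=(y,r):|X|<4,\ r>0\}$. Call the limit $v=(v_1,\dots,v_m)$. The equation for $\varphi_j$ becomes $\dv(r^2D(v_j/r))=0$, which says that $v_j$ is harmonic. On sheet $j$,
\begin{equation}\label{limits}
\xi\cdot\nu/\lambda\to v_j-r\partial_rv_j,\qquad\nu_y/\lambda\to-D_yv_j .
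\end{equation}
If $a=a_k\in L^\perp$ and $Q(a)\le C\lambda^2$, then $|a|\to0$, so $a\cdot\nu=a\cdot\bn_j+o(\lambda)$ on sheet $j$. We may assume that the $2$-planes $\{(a\cdot\bn_j)_j:a\in L^\perp\}\subset\R^m$ converge to a $2$-plane $\Lambda$.

\step{Step 2: the boundary values lie in $\Lambda$.} Let $|y_0|\le2$ and $X_0=(y_0,0)$. Choose $z\in S$ tending to $y_0$. By \eqref{key}, $(z_\xi\cdot\bn_j/\lambda)_j$ subconverges to some $\kappa\in\Lambda$ with $|\kappa|\le C$. By \eqref{split}, \eqref{limits} and the bound on $I(z)$, the harmonic function $R=v-\kappa-(X-X_0)\cdot Dv$ satisfies
\[
\int_{\{|X-X_0|<1,\ r>0\}}|R|^2\,|X-X_0|^{-n-2}\,dX\le C .
\]
The mean value property gives $|R(y_0,r)|\le Cr$ for $r\le1/2$. On this segment $R=-r^2\partial_r((v-\kappa)/r)$. Integrating, we find $|v(y_0,r)-\kappa|\le Cr\log(1/r)$. So $v$ is bounded, and continuous up to $\{r=0\}$, with boundary values in $\Lambda$. Since $0\in S$, we have $v(0)=0$.

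\step{Step 3: the Neumann condition.} Fix a unit vector $e\in\Lambda$. Choose $a=a_k\in L^\perp$ with $(a\cdot\bn_j)_j\to e$. Then $Q(a)\to1$ and $|a|\lambda\to0$. Let $\zeta\in C_c^\infty(\{|y|<2\})$ have integral zero, and let $\chi$ be as in \eqref{neartilt}. Testing with $\zeta\chi a$ gives
\[
\int\zeta\chi'\big(a\cdot e_r-(a\cdot\nu)(\nu\cdot e_r)\big)=\int\chi\,(a\cdot\nu)\,\nu_y\cdot D\zeta+O(|a|\lambda^2).
\]
By \eqref{tube}, the right side is at most $(C_\zeta\tau^{1/2}+o(1))\lambda$ in modulus. On sheet $j$, the bracket on the left times $W$ equals
\[
a\cdot\omega_j+(a\cdot\bn_j)\,\partial_r\big(r(\varphi_j-\varphi_j(0,1))\big)+O(|a|\lambda^2).
\]
The constant $a\cdot\omega_j$ contributes nothing, since $\zeta$ has integral zero. Put $u=e\cdot v$ and $\gamma_\zeta(r)=\int u(y,r)\zeta(y)\,dy$. Dividing by $\lambda$ and passing to the limit gives $|\int\chi'\gamma_\zeta'\,dr|\le C_\zeta\tau^{1/2}$.

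For any $\zeta$, the function $\gamma_\zeta''=-\int u\,\Delta\zeta\,dy$ is bounded, so $\gamma_\zeta'(0)$ exists. Letting $\tau\to0$ shows that $\gamma_\zeta'(0)=0$ when $\zeta$ has integral zero. Hence $\gamma'_\zeta(0)=c\int\zeta\,dy$ for all $\zeta$, with a constant $|c|\le C$. So the even reflection of $u-cr$ is harmonic.

By Step 2, the component of $v$ orthogonal to $\Lambda$ has a harmonic odd reflection. Therefore $v$ is smooth up to $\{r=0\}$, and for $|X|\le1$,
\begin{equation}\label{taylor}
|v-r\beta-By|\le C|X|^2,\qquad|D(v-r\beta-By)|\le C|X| .
\end{equation}
Here $\beta\in\R^m$, and $B:L\to\Lambda$ is linear with $|B|\le C$.

\step{Step 4: the new axis.} Choose linear maps $\Gamma=\Gamma_k:L\to L^\perp$ with $(\Gamma y\cdot\bn_j/\lambda)_j\to By$. Then $Q(\Gamma y)\le C\lambda^2|y|^2$ and $|\Gamma|\le C\lambda/\theta$. Let $L'$ be the graph of $\Gamma$. The projection of $\nu$ onto $L'$ has length at most $|\nu_y+\Gamma^*\nu_\xi|$. Also $x$ and $\xi-\Gamma y$ have the same component normal to $L'$. Hence
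\[
e_{L'}\le2\big((\xi-\Gamma y)\cdot\nu\big)^2+3|\xi-\Gamma y|^2\,|\nu_y+\Gamma^*\nu_\xi|^2 .
\]
On $B_1\cap\{r\ge\tau\}$ the right side is at most $(C|x|^4+o(1))\lambda^2$, by \eqref{limits} and \eqref{taylor}.

Next we show that it has integral at most $(C\tau+o(1))\lambda^2$ over $B_1\cap\{r<\tau\}$. Since $|\Gamma^*\nu_\xi|\le C\lambda\vartheta$, this follows from \eqref{tube} for every term except $(\xi\cdot\nu)^2$. Cover $B_1\cap\{r<\tau\}$ by at most $C\tau^{1-n}$ balls $B_{4\tau}(z)$ with $z\in S$ and bounded overlap. On each ball, \eqref{split} and \eqref{key} give
\[
(\xi\cdot\nu)^2\le C\big(((x-z)\cdot\nu)^2+\tau^2|\nu_y|^2+\lambda^2\vartheta^2\big).
\]
The first term has integral at most $C\tau^{n+2}\lambda^2$ on each ball, and \eqref{tube} bounds the other two.

Letting $k\to\infty$ and then $\tau\to0$, we conclude that
\[
E(V_\sigma,L')^2\le(C\sigma^2+\sigma^{1-n/p}+o(1))\lambda^2 .
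\]
Fix $\sigma$ so that $C\sigma^2+\sigma^{1-n/p}<1/32$. Condition (i) is inherited. Condition (ii) holds because $S\cap B_4$ and $L'$ both converge to $L$. Finally, by \eqref{sheets} both sets $\cN$ are within Hausdorff distance $C\lambda$ of $\{\pm\bn_j\}$.
\end{proof}

\begin{cor}\label{iterate}
There is $\eps_1>0$ such that the following holds. If $(V,L,\lambda)$ is $\eps$-open with $\eps\le\eps_1$, then there are axes $L_i$ for which $(V_{\sigma^i},L_i,4^{-i}\lambda)$ is $(2\cdot4^{-i}\eps)$-open, with
\[
\dist(L_i,L)\le C\eps,\qquad\dist_{\Hh}\big(\cN(V_{\sigma^i},L_i),\cN(V,L)\big)\le C\lambda .
\]
Some tangent cone of $V$ at $0$ is a non-planar book of density $\Theta_0$.
\end{cor}

\begin{proof}
At step $i$ the opening changes by at most $2C_14^{-i}\lambda$. So it stays above $\theta(V,L)/2$, and Lemma \ref{decay} can be iterated. A subsequence of $V_{\sigma^i}$ converges to a book. By \eqref{sheets} this book has opening at least $\theta(V,L)/2$.
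\end{proof}

\section{Proof of the Minimum Distance Theorem subject to the induction hypotheses}\label{mdproof}

Suppose that an admissible sequence $V_k$ converges to a non-planar book $\bC$ with axis $L$ and density $\Theta_0$. By scaling, we may assume the convergence holds in $B_{20}$. We shall find a classical singularity of $V_k$.

The pages of $\bC$ have multiplicity less than $\Theta_0$, so $S(V_k)$ accumulates only on $L$. The excess tends to $0$ and the opening does not. So Lemma \ref{apriori} applies. Moreover, there are $\lambda_k,\eps_k\to0$ such that $(V_k-z,L,\lambda_k)$ is $\eps_k$-open for all $z\in S(V_k)\cap B_2$.

Apply Corollary \ref{iterate} at each such $z$. Lemma \ref{apriori} then applies to every sequence of rescalings $(V_k-z_k)_{\sigma^{i_k}}$. The limit books have axis $L$ and the same normals as $\bC$. Fix $\alpha\in(0,1)$ with $\sigma^\alpha\ge1/4$, and a small $\delta>0$ depending on $\bC$. It follows that for large $k$, the varifold $V=V_k$ has these properties for all $z\in S\cap B_2$ and $0<s\le1$.
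\begin{itemize}
\item[(a)] In $B_{2s}(z)$, the sets $S$ and $z+L$ are within Hausdorff distance $\delta s$.
\item[(b)] In $B_{2s}(z)$, the support lies within $\delta s$ of the hyperplanes through $z$ parallel to the pages of $\bC$. At distance more than $s/4$ from $z+L$, $V$ is sheeted over these hyperplanes, with gradients at most $\delta$ and $|A|\le\delta s^{\alpha-1}$.
\end{itemize}

By (a), $S\cap B_1$ is a $2\delta$-Lipschitz graph over a subset of $L$. This subset contains every $y$ with $|y|\le1/2$. Otherwise take $z\in S\cap\overline B_1$ minimizing $s=|z_y-y|>0$. Then $s$ is small, and (a) at $z$ and scale $s$ gives a closer point. Let $\gamma$ be the function whose graph is $S$.

For $x=(y,\xi)\in\spt V\setminus S$ near $0$, apply (b) with $z=(y,\gamma(y))$ and $s=|x-z|$. We find that $x-z$ is nearly parallel to exactly one $\omega$ among the page directions of $\bC$ and their opposites. The part of $V$ belonging to $\omega$ is empty, or is sheeted over
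\[
\Omega_\omega=\{y+t\omega:\ |y|<\tfrac12,\ \gamma(y)\cdot\omega<t<\tfrac12\}.
\]
It is nonempty if $\omega$ is a page direction. Each smooth sheet $u$ satisfies $|Du|\le\delta$ and $|D^2u|\le C\delta\,(t-\gamma(y)\cdot\omega)^{\alpha-1}$. Hence $u$ is $C^{1,\alpha}$ up to the boundary, with $\|Du\|_{C^{0,\alpha}}\le C\delta$, and near $0$ the boundary of its graph is $S$.

There are at least three such graphs, and two of them are transverse along $S$. Extend these two to $C^{1,\alpha}$ hypersurfaces. Their intersection is a $C^{1,\alpha}$ graph over $L$ that contains $S$. So $S$ is a $C^{1,\alpha}$ submanifold.

It remains to find a point near which the graphs meet only along $S$. Choose $z\in S\cap B_{1/4}$ at which the number of distinct tangent half-hyperplanes is largest. Two graphs with different tangent half-hyperplanes at $z$ are disjoint off $S$ near $z$. Two graphs with the same one are, by maximality, tangent along $S$ near $z$. They lie over the same $\Omega_\omega$, and are disjoint off $S$ near $z$ by Lemma \ref{hopf}(b). Thus $z$ is a classical singularity, contrary to (II). \qed

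\section{Proof of the Sheeting Theorem subject to the induction hypotheses}\label{shproof}

Now $\Theta_0=q$ is an integer, and Theorem \ref{mindist} is available for density $q$. By Corollary \ref{iterate},
\begin{equation}\label{noopen}
\text{\emph{there is no $\eps_1$-open triple.}}
\end{equation}
For $V\in\cS(B_{10})$ and a hyperplane $P'$ through $0$, put
\[
F(V,P')=\sup_{\spt V}\dist(\cdot,P')+\eta(0,10)^{1/2}.
\]

\subsection{Coarse blow-ups}

\begin{lem}\label{coarse}
Let $V_k\in\cS(B_{10})$ converge to $q|P|$, with $0\in S(V_k)$ and $F(V_k,P)\le\lambda_k$, where $0<\lambda_k\to0$. Then $I(z)\le C\lambda_k^2$ for $z\in S(V_k)\cap B_2$. Along a subsequence, $\pi(S(V_k))$ converges in $B_1^n$ to a relatively closed set $K\ni0$, and there are continuous functions $v_1\le\dots\le v_q$ on $B_1^n$ with the following properties.
\begin{itemize}
\item[(a)] The sets $\{(x',x_{n+1}/\lambda_k):x\in\spt V_k\}$ converge to $\bigcup_j\graph v_j$, locally in the Hausdorff sense over $B_1^n$.
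\item[(b)] $v_1=v_q$ on $K$. Off $K$, each $v_j$ is harmonic and is the $C^1_{\rm loc}$ limit of $\lambda_k^{-1}$ times the $j$-th sheet.
\item[(c)] The average $\bar v=q^{-1}\sum v_j$ is harmonic in $B_1^n$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{height}, $\int_{B_6}|\nu'|^2\le C\lambda^2$. The Jacobian of $\pi$ on $V$ is $|\nu_{n+1}|\ge1-|\nu'|^2$. So \eqref{alm} and the area formula give
\[
\int\psi(x-z)\le\int\psi(x'-z')\le q\int_{\R^n}\psi\,dx'+C\lambda^2 .
\]
By \eqref{mono}, $I(z)\le C\lambda^2$.

Use coordinates centred at $z\in S\cap B_2$, and put $f=x_{n+1}$. Then
\begin{align*}
\dv_V\frac{f^2x}{|x|^{n+1}}&=\frac{f^2-2f\nu_{n+1}\,x\cdot\nu+(n+1)f^2(x\cdot\nu)^2/|x|^2}{|x|^{n+1}}\\
&\ge\frac{f^2/2-2(x\cdot\nu)^2}{|x|^{n+1}} .
\end{align*}
This field is $O(|x|^{2-n})$, so after multiplication by a cutoff it may be used in the first variation. We get $\int_{B_{1/2}}f^2|x|^{-n-1}\le C\lambda^2$. By \eqref{height},
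\begin{equation}\label{holder}
|x_{n+1}-z_{n+1}|\le C\lambda s^{1/2}\qquad\text{on }\spt V\cap B_s(z),\quad s\le1/4 .
\end{equation}

Off $K$, \eqref{offS} and elliptic estimates give (b), since $h\le\lambda^2$. By \eqref{holder}, the limit set in (a) has exactly one point above each point of $K$. Defining every $v_j$ there by this point makes $v_j$ continuous. This proves (a) and (b).

For $\zeta\in C_c^\infty(B_1^n)$, test the first variation with $\zeta e_{n+1}-x_{n+1}D\zeta$. This gives
\[
\int x_{n+1}\Delta\zeta=\int x_{n+1}D^2\zeta(\nu',\nu')+O(\lambda^2)=o(\lambda).
\]
Write $x_{n+1}/\lambda=\bar v+(x_{n+1}/\lambda-\bar v)$. The second term is uniformly small near $K$. Away from $K$, its sum over the sheets tends to $0$. Since $\pi_\#\|V\|\to q\,dx'$, we obtain $\int\bar v\,\Delta\zeta\,dx'=0$.
\end{proof}

\begin{lem}\label{onesheet}
In Lemma \ref{coarse}, $v_1=v_q$ throughout $B_1^n$.
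\end{lem}

\begin{proof}
Suppose that $w=v_q-v_1$ is not identically zero.

\step{Step 1: magnification at a touching point.} Since $w(0)=0$, there is a ball $B\Subset B^n_1$ in $\{w>0\}$ with a boundary point $z$ at which $w=0$. We may assume that its inner normal at $z$ is $e_n$. By the strong maximum principle, $z\in K$. By Hopf's lemma,
\[
N(\rho):=\rho^{-1}\sup_{B^n_\rho(z)}w\ge c>0\qquad\text{for small }\rho .
\]
Hence there are $\rho_i\to0$ with $N(20\rho_i)\le2N(\rho_i/2)$; otherwise $N$ would decay geometrically.

Choose $z_k\in S(V_k)$ tending to $z$. The measures
\[
\lambda_k^{-2}\,((x-z_k)\cdot\nu)^2\,|x-z_k|^{-n-2}\,\|V_k\|\qquad\text{on }B_1(z_k)
\]
have bounded mass. They subconverge to a finite measure, whose mass on $\overline B_\rho(z)\setminus\{z\}$ tends to $0$ with $\rho$. Put
\[
V_i'=(V_k-z_k)_{\rho_i},\qquad\lambda_i'=C_0N(\rho_i/2)\lambda_k,
\]
where $C_0$ is a large constant and $k=k(i)$ grows fast enough.

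We have $|v_j-\bar v(z)|\le w+C\rho$ on $B^n_\rho(z)$, and $N\ge c$. So $V_i',\lambda_i'$ satisfy the hypotheses of Lemma \ref{coarse}. In addition,
\[
\eta(V_i';0,10)=o(\lambda_i'^2),\qquad\int_{B_2\setminus B_{1/i}}(x\cdot\nu)^2\,d\|V_i'\|=o(\lambda_i'^2).
\]
From now on $V,\lambda,v,K,w$ refer to this new sequence and its blow-up. By the choice of $\rho_i$, $w\not\equiv0$. Because $B$ was disjoint from the old set $K$, the new one misses $\{x_n>0\}$. By the last display, $x'\cdot Dv_j=v_j$ off $K$.

\step{Step 2: the blow-up is piecewise linear.} The harmonic function $x'\cdot D\bar v-\bar v$ vanishes on a half-disc, hence everywhere. So $\bar v$ is linear. After rotating $V$ through an angle $O(\lambda)$, we may assume that $\bar v=0$. Then $|v_j|\le w$.

Along each ray, $w(tx')/t$ is continuous, and is locally constant where it is positive. So $w$ is homogeneous of degree one. It is also nonnegative, and harmonic where positive, hence subharmonic. Thus $\mu=(\Delta_{\mathbb S^{n-1}}+n-1)w$ is a nonnegative measure on the sphere, and it vanishes on $\{x_n>0\}$. Pairing with $x_n$ gives $\int x_n\,d\mu=0$, so $\mu$ vanishes on $\{x_n<0\}$ as well. Pairing with $(x_n)_+$, which is justified by mollification, gives
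\[
\int_{\mathbb S^{n-1}\cap\{x_n=0\}}w\,d\Hh^{n-2}=\int(x_n)_+\,d\mu=0 .
\]
By reflection, $w$ is a multiple of $|x_n|$ on each half-disc. On a half-disc where $w>0$, each $v_j$ is harmonic and homogeneous, and vanishes on $\{x_n=0\}$. On a half-disc where $w=0$, each $v_j$ is zero. In all cases $v_j=c_j^\pm x_n$ on $\{\pm x_n>0\}$, and the $c_j^\pm$ are not all zero.

\step{Step 3: $K\subset\{x_n=0\}$.} Suppose that $K$ contains a point with $x_n<0$. Then all $c_j^-$ vanish, so some $c_j^+\ne0$. Write $x'=(y,x_n)$. Apply \eqref{height} on balls of radius $\tau$. On any fixed compact part of the cylinder over $B_1^n$, this gives
\[
\int_{\{x_n<\tau\}}|\nu'|^2\le(C\tau+o(1))\lambda^2 .
\]
On $\{x_n\ge\tau\}$ we have $\nu_y=o(\lambda)$. Hence $\int|\nu_n||\nu_y|=o(\lambda^2)$.

Let $z\in S$ tend to the given point of $K$. Let $\phi(x')=\psi((x'-z')/\rho)$, with $\rho$ so small that $\spt\phi\subset B_1^n\cap\{x_n<0\}$. Put $\phi^*(y,x_n)=\phi(y,-x_n)$. Test the first variation with the field $e_n\int_{-\infty}^{x_n}(\phi-\phi^*)(y,t)\,dt$. This gives
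\[
\int\phi\,(1-\nu_n^2)=\int\phi^*(1-\nu_n^2)+o(\lambda^2).
\]
By \eqref{mono} at $z$, rescaled, the left side is at least $q\int\phi\,dx'-o(\lambda^2)$. Computed on the sheets, the right side is
\[
\Big(q-\frac{\lambda^2}2\sum_j(c_j^+)^2\Big)\int\phi\,dx'+o(\lambda^2).
\]
This is a contradiction.

\step{Step 4: conclusion.} Let $L=\{x_n=x_{n+1}=0\}$. By Steps 2 and 3, the sheets converge in $C^1$ off $L$, so $e_L=o(\lambda^2)$ on $B_{1/2}\cap\{|x_n|\ge\tau\}$. On the rest of $B_{1/2}$ we have $e_L\le C(x_{n+1}^2+r^2|\nu'|^2)$, whose integral is at most $(C\tau+o(1))\lambda^2$. Thus $E(V_{1/20},L)=o(\lambda)$. On the other hand $\theta(V_{1/20},L)\ge c\lambda$, since $w\not\equiv0$. Condition (i) of openness follows from monotonicity, and (ii) from Step 3. This contradicts \eqref{noopen}.
\end{proof}

\begin{cor}\label{flat}
There are $\eps_2$, $\sigma'\in(0,1/10)$ and $C$, depending only on $n,p,q$, such that the following holds. If $V\in\cS(B_{10})$ satisfies condition {\rm(i)} of openness and $F(V,P)\le\eps_2$, then there is a hyperplane $P'\ni0$ with
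\[
F(V_{\sigma'},P')\le\tfrac12F(V,P),\qquad\dist(P',P)\le CF(V,P).
\]
\end{cor}

\begin{proof}
A sequence satisfying (i), with $0<\lambda_k=F(V_k,P)\to0$, converges to $q|P|$. By Lemma \ref{onesheet}, its blow-up is a single harmonic function $\bar v$, with $|\bar v|\le1$ and $\bar v(0)=0$. Let $P'$ be the graph of $\lambda_kD\bar v(0)\cdot x'$. By Lemma \ref{coarse}(a),
\[
F((V_k)_{\sigma'},P')\le\big(C\sigma'+\sigma'^{(1-n/p)/2}+o(1)\big)\lambda_k .
\]
Fix $\sigma'$ small and argue by contradiction.
\end{proof}

\subsection{Regularity at points of density $q$}
Let an admissible sequence $V_k$ converge to $q|P|$. By scaling, we may assume the convergence holds in $B_{20}$. We show that $S(V_k)\cap B_1\subset\greg V_k$ for large $k$. Then $\Hh^{n-2}(\Sigma(V_k)\cap B_1)=0$ by Proposition \ref{reduction}, and Proposition \ref{SS} completes the proof.

\step{Step 1: $C^{1,\alpha}$ sheets.} Fix a small $\delta>0$, and let $V=V_k$ with $k$ large. Iterate Corollary \ref{flat} at each $z\in S\cap B_4$. For some $\alpha=\alpha(n,p,q)\in(0,1)$, we obtain affine functions $\ell_z$ with $|D\ell_z|\le\delta$ and
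\begin{equation}\label{cone}
|x_{n+1}-\ell_z(x')|\le\delta|x'-z'|^{1+\alpha}\qquad\text{for }x\in\spt V\cap B_4(z).
\end{equation}
In particular $\Theta(z)=q$, and $z$ is the only point of the support above $z'$.

Fix a point of $S\cap B_1$ and translate it to $0$. Put $T=\pi(S)$. For $x'\in B^n_{1/2}\setminus T$, let $d=\dist(x',T)$, and let $z\in S$ attain this distance. Every sequence of rescalings $(V_k-z)_d$ converges to $q|P|$, by \eqref{cone} and monotonicity. So by \eqref{offS}, $V$ is sheeted with $q$ sheets over $B^n_{d/2}(x')$, provided $k$ is large independently of $x'$. Elliptic estimates and \eqref{cone} give, for each smooth sheet,
\[
|D\tilde u-D\ell_z|\le C\delta d^\alpha,\qquad|D^2\tilde u|\le C\delta d^{\alpha-1}\qquad\text{on }B^n_{d/4}(x').
\]

Let $u^-$ and $u^+$ be the lowest and highest heights of $\spt V$ over $B^n_{1/2}$. Let $u$ be either of these, or the function equal to a given smooth sheet on one component of $B^n_{1/2}\setminus T$ and to $u^+$ elsewhere. About every point, $u$ differs from a fixed affine function by at most $C\delta s^{1+\alpha}$ at every scale $s$. (Use Taylor's formula for $s<d/4$, and \eqref{cone} otherwise.) Hence $u\in C^{1,\alpha}$ and $\|Du\|_{C^{0,\alpha}}\le C\delta$. All these functions agree to first order on $T$.

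\step{Step 2: there are two smooth sheets.} If $T$ contains a neighbourhood of $0$, then $V=q|\graph u^+|$ near $0$, and $0$ is regular by (IV$'$). Suppose that it does not.

Consider a component of $B^n_{1/2}\setminus T$ that meets $B^n_{1/4}$. By Lemma \ref{hopf}(a), $\M\tilde u_i$ is strictly increasing in $i$ there. It takes only the values $\pm h$, so there are at most two smooth sheets. Their multiplicities add up to $q$, while $\Theta<q$ off $S$. So there are exactly two, and they are disjoint. Thus, on $B^n_{1/4}\setminus T$, the function $w=u^+-u^-$ is positive and
\begin{equation}\label{two}
\M u^\pm=\pm h,\qquad|Dw|^2\le Cw .
\end{equation}
In particular $0\in\sing_TV$. By (III), $T$ is a null set near $0$.

\step{Step 3: removal of $T$.} Let $m^\pm$ be the multiplicities of the two graphs. They are locally constant off $T$, and $m^++m^-=q$. Put $Y^\pm=Du^\pm/\sqrt{1+|Du^\pm|^2}$. Since $T$ is null, vertical variations of $V$ give, weakly near $0$,
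\begin{equation}\label{sum}
\dv(m^+Y^++m^-Y^-)=(m^+-m^-)h .
\end{equation}
Off $T$ we also have
\begin{equation}\label{diff}
\dv\big(m^-(Y^+-Y^-)\big)=2m^-h .
\end{equation}
Test \eqref{diff} with $\zeta\,\chi(w/\eps)$, where $\chi=0$ on $[0,1/2]$ and $\chi=1$ on $[1,\infty)$. By \eqref{two}, the term containing $\chi'$ is at most
\[
C\eps^{-1}\int_{\{0<w<\eps\}}|Dw|^2\,dx'\le C\,|\{0<w<\eps\}|\longrightarrow0 .
\]
So \eqref{diff} holds weakly across $T$. Adding it to \eqref{sum} gives $\M u^+=h$ near $0$. In the same way $\M u^-=-h$. Both functions are therefore smooth, and $0\in\greg V$.

This completes the induction, and with it the proof of Theorem \ref{main}. \qed

\section{Proof of the Compactness Theorem}

By Theorem \ref{main}, $|H_{V_j}|=h_j$ almost everywhere. By Allard's compactness theorem, a subsequence converges to an integral varifold $V$ with $|H|\le h$. By Lemma \ref{strong}(a), after passing to a further subsequence one of two cases occurs.
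\begin{itemize}
\item[(1)] Every point has a neighbourhood in which $V_j$ is strongly stable for all large $j$.
\item[(2)] There is a point $x_*$ such that $V_j$ is strongly stable in $U\setminus\overline B_{1/j}(x_*)$.
\end{itemize}
So Remark \ref{diag} applies, with no restriction on the density, at every point other than $x_*$.

Classical singularities are not isolated, and their tangent cones are non-planar books. Hence $V$ satisfies (II). Near a point of $\reg_1V\cup\sing_TV$, all tangent cones are then planar. By Remark \ref{diag}, such a point lies in $\greg V$, and the sheets through it have mean curvature of modulus $h$. This also holds at $x_*$, which is removable as in Step 3 of Section \ref{small}. By Lemma \ref{local}, (III) and (IV) follow.

If $h=0$, then $\greg V=\reg V$. Local strong stability passes to each component, as in the proof of Proposition \ref{reduction}. The point $x_*$ is removed as in Lemma \ref{strong}(a).

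Suppose that $h>0$. Among the smooth sheets of $V_j$ that converge to a given smooth sheet of $V$, select the outermost in the direction $-H$. By Lemma \ref{local}, only selected sheets can touch. So near a compact subset of $\greg V\setminus\{x_*\}$ they form an open and closed part of $\spt V_j$, and this part converges smoothly with multiplicity one. Restrict test functions to it. In case (1), correct their means by $o(1)$ times a fixed test function; the limit inequality is (V). In case (2), the limit inequality is strong stability off $x_*$, and hence in $U$.

In all cases $V$ belongs to $\cS$ near every point, so the conclusions of Theorem \ref{main} hold. \qed

\begin{rem}\label{example}
Theorem 2.3 of \cite{BW} asserts (V) for the limit also when $h=0$. We do not claim this, and we outline an example, not used elsewhere, that indicates why.

Let $n=2$. Let $M_1$ be the part of the catenoid in a symmetric slab slightly wider than the widest in which it is stable. Let $M_2$ be a flat disc spanning a cylinder disjoint from the slab, and let $U$ be the union of the slab and the cylinder. Let $k_i$ be the minimum of the second variation of $M_i$ over $\phi\in W^{1,2}_0$ with $\int\phi=1$. Then $-\infty<k_1<0$, and the radius of $M_2$ can be chosen so that $k_1+k_2<0<k_1/2+k_2$.

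Let $V_j$ consist of a spherical cap near $M_2$ of mean curvature $h_j\to0$, and the two surfaces of revolution tangent to $M_1$ along its neck with mean curvatures $\pm h_j$. Each half of $M_1$ is strictly stable, so these two surfaces meet only along the neck. On them a test function splits into a mean, which counts twice, and a difference, which vanishes on the neck and contributes positively. So $V_j$ satisfies (V) for large $j$, because $k_1/2+k_2>0$. The limit $2|M_1|+|M_2|$ does not, because $k_1+k_2<0$.
\end{rem}

\appendix
\section{A lemma on touching graphs}

\begin{lem}\label{hopf}
Let $\Omega\subset\R^n$ be open and connected. Let $u^-\le u^+$ be distinct functions in $C^{1,\alpha}(\overline\Omega)$, with $\|Du^\pm\|_{C^{0,\alpha}}$ small depending on $n,\alpha$. Suppose that $\M u^\pm$ are constants. Put $w=u^+-u^-$ and $c=\M u^+-\M u^-$.
\begin{itemize}
\item[(a)] Let $x\in\Omega$ and $d=\dist(x,\partial\Omega)\le1$. Suppose that $w=|Dw|=0$ at a point of $\partial\Omega$ nearest to $x$. Then $c>0$, and with $C=C(n,\alpha)$,
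\[
w(x)\le Ccd^2,\qquad|Dw(x)|^2\le Cc\,w(x).
\]
\item[(b)] Suppose that $\Omega$ is a $C^1$ domain near $z\in\partial\Omega$, and that $w=|Dw|=0$ on $\partial\Omega$ near $z$. Then $w>0$ in $\Omega$ near $z$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\dv(aDw)=c$, where the matrix $a$ is close to the identity in $C^{0,\alpha}$.

(a) Let $x_0$ be the nearest point. Solve $\dv(aDb)=-c_+$ in $B_d(x)$ with zero boundary values. Then $b\ge0$ and $|Db|\le Cc_+d$, by \cite[Theorems 8.33, 8.34]{GT}. By the same theorems, the solution of the homogeneous equation in $B_d(x)\setminus B_{d/2}(x)$, with values $1$ on the inner sphere and $0$ on the outer, is after scaling $C^1$-close to the corresponding harmonic function. So its gradient at $x_0$ has length at least $1/(Cd)$. Comparing it with the nonnegative supersolution $w+b$ gives
\[
\inf_{B_{d/2}(x)}(w+b)\le Cd\,|D(w+b)(x_0)|\le Cc_+d^2 .
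\]
If $c\le0$, the strong maximum principle gives $w\equiv0$, which is excluded. So $c>0$. Then $w+b$ is a solution, and Harnack's inequality gives $w(x)\le Ccd^2$.

If $w(x)=0$, then $Dw(x)=0$. Otherwise put $\rho=(w(x)/(4Cc))^{1/2}\le d/2$. Harnack's inequality gives $w\le C'w(x)$ on $B_{\rho/2}(x)$. The gradient estimate then gives $|Dw(x)|\le C'(w(x)/\rho+c\rho)$, which is the claim.

(b) Suppose that $w(x_i)=0$ with $x_i\in\Omega$ and $x_i\to z$. Put $d_i=\dist(x_i,\partial\Omega)$. By (a), the functions $w(x_i+d_i\,\cdot)/d_i^2$ subconverge on a half-space $\{t>0\}$. The limit $w_\infty$ solves $\dv(a(z)Dw_\infty)=c$, satisfies $0\le w_\infty\le Ct^2$, and vanishes at an interior point. Let $c't^2$, with $c'>0$, solve the same equation. Then $w_\infty-c't^2$ solves the homogeneous equation and is $O(t^2)$. By reflection and Liouville's theorem it is zero. So $w_\infty>0$ in the half-space, a contradiction.
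\end{proof}

\begin{thebibliography}{Sim93}
\bibitem[All]{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.
\bibitem[Alm]{Alm} F. J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem[BdC]{BdC} J. L. Barbosa and M. do Carmo, \emph{Stability of hypersurfaces with constant mean curvature}, Math. Z. 185 (1984), 339--353.
\bibitem[Bel]{Bel} C. Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. 240 (2025), 1--34.
\bibitem[BW]{BW} C. Bellettini and N. Wickramasekera, \emph{Stable CMC integral varifolds of codimension 1: regularity and compactness}, arXiv:1802.00377.
\bibitem[BW2]{BW2} C. Bellettini and N. Wickramasekera, \emph{Stable prescribed-mean-curvature integral varifolds of codimension 1: regularity and compactness}, arXiv:1902.09669.
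\bibitem[Bra]{Bra} K. A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.
\bibitem[Caf]{Caf} L. A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998), 383--402.
\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem[HS]{HS} R. Hardt and L. Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. 110 (1979), 439--486.
\bibitem[MS]{MS} J. H. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.
\bibitem[MW]{MW} P. Minter and N. Wickramasekera, \emph{A structure theory for stable codimension 1 integral varifolds with applications to area minimising hypersurfaces mod $p$}, J. Amer. Math. Soc. 37 (2024), 861--927.
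\bibitem[MX]{MX} P. Minter and Z. Xiao, \emph{An optimal regularity theory for immersed stable minimal hypersurfaces with small singular set}, arXiv:2605.05041.
\bibitem[SS]{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981), 741--797.
\bibitem[Sim83]{Sim83} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem[Sim93]{Sim93} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993), 585--652.
\bibitem[Sis]{Sis} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968), 62--105.
\bibitem[WZ]{WZ} G. Wang and X. Zhang, \emph{Regularity of branched stable minimal immersed hypersurfaces}, arXiv:2607.29632.
\bibitem[Whi]{Whi} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997), 1--35.
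\bibitem[Wic]{Wic} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014), 843--1007.
\end{thebibliography}

\end{document}
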